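\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\IBr}{\mathrm{IBr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sz}{\mathrm{Sz}}
\newcommand{\Tr}{\mathrm{Tr}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bZ}{\mathbf{Z}}

\begin{document}

\title{On Gauss sums and Gluck's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
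\subjclass[2020]{Primary 20C15; Secondary 20C20, 11T24}
\keywords{Character degrees, Gluck's conjecture, $k(GV)$ theorem, Gauss sums}

\begin{abstract}
Cossey, Halasi, Mar\'oti and Nguyen bounded the index of the Fitting
subgroup of certain $\pi$-solvable groups by the cube, and in most cases by
the square, of the largest character degree. We give a simpler proof, which
needs no base size theorem, no structure theory of primitive linear groups
and no computer. Its main ingredient is a generalized character whose values
are products of Gauss sums. The same character gives a short
classification-free proof of the $k(GV)$ theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group. We write $b(G)$ for the maximal degree of its
irreducible complex characters, $k(G)$ for its class number, and $\bF(G)$,
$\bF^*(G)$, $\Phi(G)$ for its Fitting, generalized Fitting and Frattini
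subgroups. In 1985 D.~Gluck~\cite{Gluck} conjectured that
$|G:\bF(G)|\le b(G)^2$ when $G$ is solvable. A.~Moret\'o and
T.\,R.~Wolf~\cite{MW} obtained the exponent $3$ from a theorem of
\'A.~Seress~\cite{Seress} on bases. B.~Zhang~\cite{Zhang} has recently proved
the conjecture, using a classification of solvable quasi-primitive linear
groups without regular orbits together with machine computations.

Our subject is the following theorem of J.\,P.~Cossey, Z.~Halasi, A.~Mar\'oti
and H.\,N.~Nguyen, in which $G$ need not be solvable.

\begin{theorem}[{\cite[Theorem 1]{CHMN}}]\label{main}
Let $\pi$ be the set of primes dividing $|\bF^*(G/\Phi(G))|$, and suppose
that the finite group $G$ is $\pi$-solvable. Then $|G:\bF(G)|\le b(G)^3$. If
neither $64$ nor $81$ divides $|\bF(G/\Phi(G))|$, then
$|G:\bF(G)|\le b(G)^2$.
\end{theorem}

In \cite{CHMN} this is deduced from a computer check and the base size
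theorem of Halasi and Mar\'oti~\cite{HM}. The proof of the latter treats
imprimitive, semilinear, tensor, symplectic type and almost quasisimple groups
in turn. It rests on \cite{Seress}, on the work of Halasi and
K.~Podoski~\cite{HP}, and on the classification of finite simple groups.

We replace all of this by an average. For a linear group on a finite vector
space $V$, put
\[\delta(h)=\delta_V(h)=|V:\bC_V(h)|.\]
In a coprime action we construct a generalized character $f$, with cyclotomic
coefficients, which involves every irreducible character and satisfies
$|f|^2=\delta$. Hence the class number of the group is at most the mean value
of $\delta$. Since $h$ fixes a random vector with probability $1/\delta(h)$,
averaging over the stabilizers of vectors cancels $\delta$. This leads to the
next result.

\begin{theorem}\label{kGV}
Let a finite group $H$ act faithfully and completely reducibly on a finite
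vector space $V$ of characteristic $p$. Suppose that $p\nmid |H|$, or that
$p\ge5$ and $H$ is $p$-solvable. Then $k(V\rtimes H)\le|V|$.
\end{theorem}

The first case is the $k(GV)$ theorem, whose proof was completed in
\cite{GMRS} with the help of the classification. We do not quote it, but prove
it. We know of no earlier classification-free proof, and no earlier statement
of the second case.

Our proofs of Theorem~\ref{kGV}, of the quadratic bound in
Theorem~\ref{main}, and of the cubic bound for solvable groups use no
classification theorem at all. For the cubic bound in non-solvable groups, one
paragraph (in Lemma~\ref{sylow}) uses the Odd Order Theorem and the
determination of the simple $3'$-groups. Both are used in \cite{HM} too. We do
not recover Zhang's quadratic bound for the solvable groups with
$|\bF(G/\Phi(G))|$ divisible by $64$ or $81$.

Several ideas are borrowed. Counting characters by the norm of a generalized
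character goes back to R.~Brauer and W.~Feit~\cite{BF}. The function $\delta$
is due to R.~Kn\"orr~\cite{Knorr}. The closest precedent for our argument is
the work of G.\,R.~Robinson and J.\,G.~Thompson~\cite{RT}, who exploit a square
root of $\delta$ for self-dual modules. The point here is that no self-duality
is needed. Up to normalization, the values of $f$ are the Gauss sums of
T.~Kondo~\cite{Kondo}. That they should form a generalized character was
suggested by a theorem of T.-J.~Li and J.~Shotton~\cite{LS} on Gelfand--Graev
representations. Our direct proof imitates the description of local constants
by $L$-functions, as in \cite{Deligne}. The passage from stabilizers to
character degrees follows \cite{Gluck}, \cite{CHMN} and \cite{Zhang}.

We construct $f$ in Section~\ref{gauss} and collect two facts on stabilizers
in Section~\ref{stabilizers}. Theorem~\ref{kGV} is proved in
Section~\ref{large}. Section~\ref{small} deals with the primes $2$ and $3$,
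and Section~\ref{final} contains the proof of Theorem~\ref{main}.

\section{Gauss sums}\label{gauss}

Fix a prime $p$ and a primitive complex $p$-th root of unity $\zeta$. In this
section $V$ is a vector space of dimension $n\ge1$ over $\FF_p$.

Let $\xi$ generate the multiplicative group of the field of order $p^{n!}$.
For $j\le n$ let $\xi_j$ be its norm to $\FF_{p^j}$, a generator of
$\FF_{p^j}^\times$, and let $\Tr_j\colon\FF_{p^j}\to\FF_p$ be the trace. For
$\epsilon\in\CC$ with $\epsilon^{p^j-1}=1$, define the Gauss sum
\[g_j(\epsilon)=-\sum_{a=0}^{p^j-2}\zeta^{\Tr_j(\xi_j^a)}\epsilon^a .\]
Clearly $g_j(1)=1$ and $g_j(\epsilon^p)=g_j(\epsilon)$. If $\epsilon\ne1$,
then $g_j(\epsilon)\equiv-\sum_a\epsilon^a=0$ modulo $1-\zeta$ in the ring of
algebraic integers. We also need two classical identities
\cite[Chapters 8, 10 and 11]{IR}, the second of which is the Hasse--Davenport
relation:
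\begin{equation}\label{HD}
|g_j(\epsilon)|^2=p^j\quad(\epsilon\neq1),\qquad
g_{jt}(\epsilon)=g_j(\epsilon)^t\quad(jt\le n).
\end{equation}

Let $h\in\GL(V)$ be $p$-regular, and lift its eigenvalues to complex roots of
unity as in the definition of Brauer characters. The resulting multiset is
stable under $\epsilon\mapsto\epsilon^p$. It is therefore a union of orbits
$O$ of this map, with multiplicities $m_O$ such that $\sum m_O|O|=n$. Put
\[f(h)=\prod_O g_O^{\,m_O},\qquad\text{where }
g_O=g_{|O|}(\epsilon)\text{ for }\epsilon\in O.\]
The multiplicity of the orbit $\{1\}$ is $\dim\bC_V(h)$. Hence
\begin{equation}\label{values}
|f(h)|^2=\delta(h),\qquad f(1)=1,\qquad
f(h)\equiv0\pmod{1-\zeta}\ \text{ for }h\ne1.
\end{equation}

\begin{proposition}\label{integral}
The restriction of $f$ to any $p'$-subgroup $K$ of $\GL(V)$ is a
$\ZZ[\zeta]$-linear combination of irreducible characters of $K$.
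\end{proposition}

\begin{proof}
Let $R$ be the ring of all such combinations, viewed as functions on $K$. We
shall find a multiple of $f$ among the coefficients of a power series over
$R$.

For $h\in K$ let $c_h(X)=\prod(X-\epsilon)$, the product over the $n$ lifted
eigenvalues of $h$. Up to sign, its coefficients are the values of the Brauer
characters of the exterior powers of $V$. These are ordinary characters of the
$p'$-group $K$, so the $c_h$ are the values of one monic polynomial
$c\in R[X]$. Now $c_h(X^p)=\prod(X^p-\epsilon^p)$ is divisible by $c_h(X)$ for
every $h$, so the remainder of $c(X^p)$ on division by $c(X)$ is zero. Thus
\[F\colon r(X)\mapsto r(X^p)\]
is an endomorphism of the free $R$-module $R[X]/(c)$ of rank $n$. Writing $X$
also for multiplication by $X$, we have $FX=X^pF$.

For $j\le n$ and $x=\xi_j^a$ with $0\le a<p^j-1$, define
\[S_j(x)=\zeta^{\Tr_j(x)}X^aF^j .\]
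If $jt\le n$, then $x=\xi_{jt}^{a(1+p^j+\dots+p^{j(t-1)})}$ and
$\Tr_{jt}(x)=t\,\Tr_j(x)$, so that $S_{jt}(x)=S_j(x)^t$. Choose one root $x$
of each monic irreducible polynomial over $\FF_p$ of degree $d(x)\le n$,
omitting $x=0$, and form the finite product
\[L(T)=\prod_x\det\bigl(1-T^{d(x)}S_{d(x)}(x)\bigr)^{-1}\in R[[T]].\]

We evaluate everything at a fixed $h\in K$. The module becomes
\[\CC[X]/(c_h)=\bigoplus_O\bigoplus_{\epsilon\in O}\CC[X]/(X-\epsilon)^{m_O}.\]
The $\epsilon$-component of $r(X^{p^j})$ depends only on the
$\epsilon^{p^j}$-component of $r$. So only the summands with
$\epsilon^{p^j}=\epsilon$ contribute to the trace of $X^aF^j$. On such a
summand, $X^aF^j$ sends $(X-\epsilon)^s$ to $\epsilon^ap^{js}(X-\epsilon)^s$
plus higher powers of $X-\epsilon$. Therefore, for all $a\ge0$ and $j\ge1$,
\begin{equation}\label{trace}
\tr(X^aF^j)=\sum_{O:\ |O|\text{ divides }j}\ \sum_{\epsilon\in O}\epsilon^a
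\sum_{s=0}^{m_O-1}p^{js}.
\end{equation}
In particular $\tr S_j(x^p)=\tr S_j(x)$. Now use
$\log\det(1-A)^{-1}=\sum_{t\geq 1}\tr(A^t)/t$, followed by \eqref{trace} and
\eqref{HD}. Modulo $T^{n+1}$ we get
\begin{align*}
\log L(T)&\equiv\sum_{j=1}^n\frac{T^j}{j}
\sum_{x\in\FF_{p^j}^\times}\tr S_j(x)\\
&=-\sum_{j=1}^n\frac{T^j}{j}\sum_{O:\ |O|\text{ divides }j}
|O|\,g_O^{\,j/|O|}\sum_{s=0}^{m_O-1}p^{js}.
\end{align*}
This says that
\[L(T)\equiv\prod_O\prod_{s=0}^{m_O-1}\bigl(1-g_O\,(p^sT)^{|O|}\bigr)
\pmod{T^{n+1}}.\]
In the same way, \eqref{trace} with $a=0$ gives
\[\det(1-TF)=\prod_O\prod_{s=0}^{m_O-1}\bigl(1-(p^sT)^{|O|}\bigr).\]

Both double products have degree $n$. So if $u\in R$ is the coefficient of
$T^n$ in $\det(1-TF)$, then the coefficient of $T^n$ in $L(T)$ is $uf$, and
hence $uf\in R$. Each value of $u$ has the form $\pm p^i$. Expanding the
identity $\prod_{\alpha\in u(K)}(u-\alpha)=0$ shows that $p^N\in uR$ for some
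$N$. Consequently $p^N[f,\theta]\in\ZZ[\zeta]$ for all $\theta\in\Irr(K)$.
Since $|K|[f,\theta]$ is an algebraic integer and $p\nmid|K|$, it follows that
$[f,\theta]\in\ZZ[\zeta]$.
\end{proof}

\begin{corollary}\label{coprime}
Let $K$ be a $p'$-subgroup of $\GL(V)$. Then $[f,\theta]$ is a non-zero
element of $\ZZ[\zeta]$ for every $\theta\in\Irr(K)$, and
\[k(K)\le\frac1{|K|}\sum_{h\in K}\delta(h)\le|V|.\]
\end{corollary}

\begin{proof}
By \eqref{values} we have $|K|[f,\theta]\equiv\theta(1)\pmod{1-\zeta}$. As
$p\nmid\theta(1)$, this forces $[f,\theta]\neq0$. Thus $|[f,\theta]|^2$ is a
totally positive algebraic integer, and the inequality of the means shows that
its Galois conjugates have average at least $1$. Now average the identity
\[\frac1{|K|}\sum_{h\in K}\delta(h)=[f,f]=\sum_{\theta}|[f,\theta]|^2,\]
whose left side is rational, over the Galois group of $\QQ(\zeta)$.
\end{proof}

\section{Stabilizers}\label{stabilizers}

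Let $H$ act on a finite module $V$, and write $H_v$ for the stabilizer of
$v\in V$. We use three invariants:
\begin{gather*}
k(H,V)=\sum_{v\in V/H}k(H_v),\\
\kappa(H,V)=\min_{v\in V}\frac{k(H_v)}{|H:H_v|},\qquad
m(H,V)=\max_{v\in V}|H:H_v|,
\end{gather*}
where $V/H$ is a set of orbit representatives. The orbit lengths add up to
$|V|$, so
\begin{equation}\label{kappa}
\kappa(H,V)\le k(H,V)/|V|.
\end{equation}
If $V=\Irr(A)$ for an abelian group $A$ on which $H$ acts, then each $v$
extends to $A\rtimes H_v$. By Clifford theory, the irreducible characters of
$A\rtimes H$ are then labelled by the pairs $(v,\theta)$ with $v\in V/H$ and
$\theta\in\Irr(H_v)$, and they have degrees $|H:H_v|\theta(1)$. In particular
$k(A\rtimes H)=k(H,V)$.

\begin{lemma}\label{average}
Let $H\le\GL(V)$, and suppose that every subgroup $L$ of $H$ satisfies
\begin{equation}\label{mean}
k(L)\le\frac1{|L|}\sum_{h\in L}\delta(h).
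\end{equation}
Then $k(H,V)\le|V|$.
\end{lemma}

\begin{proof}
We have
\[k(H,V)=\sum_{v\in V}\frac{|H_v|k(H_v)}{|H|}
\le\frac1{|H|}\sum_{v\in V}\sum_{h\in H_v}\delta(h)
=\frac1{|H|}\sum_{h\in H}|\bC_V(h)|\delta(h)=|V|.\qedhere\]
\end{proof}

Recall from \cite{Gallagher} that $k(X)\le k(N)k(X/N)$ for
$N\trianglelefteq X$, and that $k(Y)\le|X:Y|k(X)$ for $Y\le X$. The next lemma
is the usual reduction to irreducible modules; compare \cite[Section 3]{CHMN}
and \cite[Section 2]{Zhang}.

\begin{lemma}\label{sum}
Let $V=U\oplus W$ as $H$-modules, and put $N=\bC_H(U)$ and $\bar H=H/N$. Then
\[\kappa(H,V)\le\kappa(\bar H,U)\kappa(N,W),\qquad
m(H,V)\ge m(\bar H,U)m(N,W).\]
\end{lemma}

\begin{proof}
Let $v=u+w$ with $u\in U$ and $w\in W$. Then $H_v\cap N=N_w$, and
$Y=H_vN/N$ lies in $\bar H_u$. Both claims follow from
\begin{align*}
|H:H_v|&=|\bar H_u:Y|\,|\bar H:\bar H_u|\,|N:N_w|,\\
k(H_v)&\le k(Y)k(N_w)\le|\bar H_u:Y|\,k(\bar H_u)\,k(N_w).\qedhere
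\end{align*}
\end{proof}

\section{Proof of Theorem \ref{kGV}}\label{large}

The dual of a faithful completely reducible module is again one, so it is
enough to prove that $k(H,V)\le|V|$. For $p\nmid|H|$ this follows at once from
Corollary~\ref{coprime} and Lemma~\ref{average}. The $k(GV)$ theorem is
therefore proved.

For the second case we establish \eqref{mean} one block at a time. We use the
following classical facts about a $p$-solvable group $X$.
\begin{enumerate}
\item[(a)] Each irreducible Brauer character of $X$ lifts to an ordinary
character with values in a cyclotomic field of conductor prime to $p$. This is
Isaacs' form of the Fong--Swan theorem \cite{Isaacs}.
\item[(b)] Each projective indecomposable character of $X$ is induced from an
irreducible character of a Hall $p'$-subgroup (Fong; see
\cite[Chapter 10]{Navarro}).
\item[(c)] The $k(GV)$ theorem implies that a $p$-block of $X$ with defect
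group $D$ has at most $|D|$ irreducible characters (Nagao~\cite{Nagao}).
\end{enumerate}

For the rest of this section, $p\ge5$ and $H\le\GL(V)$ is $p$-solvable and
completely reducible. The first lemma adapts Schur's proof of Minkowski's
bound for finite rational matrix groups.

\begin{lemma}\label{minkowski}
Every $p$-subgroup $D$ of $H$ contains an element $y$ with
$\delta(y)\ge|D|^2$.
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the valuation ring of the maximal unramified extension $E$
of $\QQ_p$. The Brauer group of $E$ is trivial \cite[Chapter XII]{Serre}, so
the lifts in (a) are afforded over $E$. Applying this to the simple summands
of $V\otimes\overline{\FF}_p$, we obtain an $\mathcal OH$-lattice $M$ with
$M/pM\cong V\otimes\overline{\FF}_p$. Let $\chi$ be its character and $n$ its
rank.

The $p^i$-th cyclotomic polynomial is irreducible over $E$. So the
characteristic polynomial of $y\in D$ on $M$ is a product of these
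polynomials, say with multiplicities $e_0,e_1,\dots$. Hence
\[n-\chi(y)=p\,j(y),\qquad\text{where }
j(y)=e_1+\sum_{i\ge2}(p-1)p^{i-2}e_i,\]
and $j(y)>0$ for $y\ne1$. Intersect $M$ with a composition series of
$M\otimes E$ under $\langle y\rangle$. Each factor is a lattice of rank one
over a discrete valuation ring $\mathcal O[\omega]$, where $\omega$ is a root
of unity of $p$-power order, and so it is a cyclic module. Thus $y$ has at
most $\sum e_i$ Jordan blocks on $V$, and
\[\log_p\delta(y)\ge\sum_{i\ge1}\bigl((p-1)p^{i-1}-1\bigr)e_i\ge(p-2)j(y).\]

Choose $y\in D$ with $J=j(y)$ maximal. The generalized character
$\prod_{j=1}^J(\chi-n+pj)$ of $D$ vanishes off the identity, so $|D|$ divides
its degree $p^JJ!$. Therefore
$|D|^2\le p^{2J+2J/(p-1)}\le p^{3J}\le\delta(y)$.
\end{proof}

\begin{lemma}\label{blocks}
Every subgroup $L$ of $H$ satisfies \eqref{mean}.
\end{lemma}

\begin{proof}
Let $y\in L$ be a $p$-element, and put $C=\bC_L(y)$ and $W=\bC_V(y)$. Let
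$C^0$ be the set of $p$-regular elements of $C$. If $1\ne s\in C^0$, then $y$
fixes a non-zero vector of $[V,s]$, and $s$ moves this vector. Hence
\begin{equation}\label{faithful}
\text{a Hall $p'$-subgroup of $C$ acts faithfully on $W$.}
\end{equation}

Let $f$ be the function of Section~\ref{gauss} for the space $W$, regarded as
a class function on $C^0$, and write $f=\sum_{\varphi\in\IBr(C)}a_\varphi
\varphi$. The coefficient $a_\varphi$ is the inner product of $f$ with a
projective indecomposable character. By (b), Frobenius reciprocity and
Corollary~\ref{coprime}, it is a non-zero element of $\ZZ[\zeta]$.

For a block $\beta$ of $C$, let $d(\beta)$ be its defect, $\Gamma_\beta$ its
Cartan matrix, and $a_\beta$ the column $(a_\varphi)_{\varphi\in\IBr(\beta)}$.
The Gram matrix of $\IBr(C)$ is the inverse Cartan matrix, and
$p^{d(\beta)}\Gamma_\beta^{-1}$ is integral and positive definite
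\cite[Chapters 2 and 3]{Navarro}. So
$p^{d(\beta)}a_\beta^{t}\Gamma_\beta^{-1}\overline{a_\beta}$ is a totally
positive algebraic integer. Averaging over the Galois group as before, we get
\[\frac1{|C|}\sum_{s\in C^0}\delta_W(s)
=\sum_\beta a_\beta^{t}\Gamma_\beta^{-1}\overline{a_\beta}
\ge\sum_\beta p^{-d(\beta)}.\]
Since $\delta(ys)=\delta(y)\delta_W(s)$, it follows that
\[\frac1{|L|}\sum_{h\in L}\delta(h)\ge\sum_{(y,\beta)}\delta(y)\,p^{-d(\beta)}.\]
Here $y$ runs over representatives of the classes of $p$-elements of $L$, and
$\beta$ over the blocks of $\bC_L(y)$.

Now let $B$ be a block of $L$ with defect group $D$, and take $y\in D$ as in
Lemma~\ref{minkowski}. After conjugation, $y$ is one of our representatives.
Because $y\in D$, some block $\beta$ of $\bC_L(y)$ induces $B$, and then
$p^{d(\beta)}\le|D|$ \cite[Chapter 4]{Navarro}. The term of $(y,\beta)$ is at
least $|D|$, which by (c) is at least the number of irreducible characters in
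$B$. Distinct blocks $B$ give distinct pairs, so the sum is at least $k(L)$.
\end{proof}

Lemmas~\ref{blocks} and~\ref{average} complete the proof of Theorem~\ref{kGV}.

\begin{remark}
The second case of Theorem~\ref{kGV} fails for $p=2$ and $p=3$, since
$\mathrm{AGL}(2,2)$ has $5$ classes and $\mathrm{AGL}(2,3)$ has $11$.
\end{remark}

\section{Characteristics two and three}\label{small}

We begin with a special case of a theorem of T.\,M.~Keller and
Y.~Yang~\cite{KY}, which has a short direct proof. Note that it gives a
regular orbit when the group is abelian.

\begin{lemma}\label{classtwo}
Let $V$ have characteristic $p$, and let $Q\le\GL(V)$ be a nilpotent
$p'$-group of class at most $2$. Then $|Q:Q'|\le m(Q,V)$.
\end{lemma}

\begin{proof}
We induct on $\dim V$. For $N\trianglelefteq Q$ we have
$|Q:Q'|\le|Q/N:(Q/N)'|\,|N:N'|$. So by Maschke's theorem and Lemma~\ref{sum}
we may assume that $V$ is irreducible. Then $Z=\bZ(Q)$ is cyclic and acts
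freely on the non-zero vectors. Take $u\ne0$ and put $A=Q_u$. As $A\cap Z=1$
and $Q'\le Z$, the group $A$ is abelian. We may assume that it contains an
element $x$ of prime order $q$.

The map $g\mapsto[x,g]$ is a homomorphism onto the subgroup of order $q$ of
$Q'$. Its kernel $M=\bC_Q(x)$ has index $q$ and contains $A$. Fix $g\notin M$,
and put $z=[x,g]$ and $W=\bC_V(x^g)$. Then $W$ is non-zero and $M$-invariant,
and $x$ acts on it as $z^{-1}$. In particular $W\cap\bC_V(x)=0$.

Suppose that $a\in A$ acts trivially on $W$. Then so does $[a,M]\le Z$, and
hence $a$ centralizes $M$. Thus $[a,g]^q=[a,g^q]=1$, so $[a,g]=z^i$ for some
$i$, and $ax^{-i}\in A\cap Z=1$. Now $a=x^i$ acts on $W$ as $z^{-i}$, which
forces $a=1$. So $A$ is faithful on $W$, and by induction $A_w=1$ for some
$w\in W$. Then $M_{u+w}=1$, whence $m(Q,V)\ge|M|\ge|Q:Q'|$.
\end{proof}

For the rest of this section, $V$ has characteristic $p\in\{2,3\}$ and
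$H\le\GL(V)$ is $p$-solvable and irreducible. Then $\bO_p(H)=1$, so
$\bF^*(H)$ is a $p'$-group. Recall that it contains its centralizer.

\begin{lemma}\label{sylow}
If $P$ is a Sylow $p$-subgroup of $H$, then $k(P)\le m(H,V)$.
\end{lemma}

\begin{proof}
We first find a nilpotent $p'$-subgroup $N$ of $H$ that is normalized by $P$
and on which $P$ acts faithfully. If the layer $\bE(H)$ is trivial, as it is
for solvable $H$, take $N=\bF(H)$.

Suppose that $\bE(H)\ne1$. Then $p=3$ by the Odd Order Theorem \cite{FT}.
Every non-abelian simple $3'$-group is a Suzuki group $\Sz(q)$
\cite{Glauberman}, and $\Aut(\Sz(q))$ is the extension of $\Sz(q)$ by its
field automorphisms \cite{Suzuki}. So an automorphism of order $3$ is
conjugate to a field automorphism, has centralizer $\Sz(q^{1/3})$, and
centralizes no Sylow $2$-subgroup. Let $T$ be a $P$-invariant Sylow
$2$-subgroup of $\bE(H)$. An element of order $3$ in $\bC_P(T)$ normalizes
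each component, and by the above it centralizes each component. Hence
$N=\bF(H)T$ will do.

By Thompson's critical subgroup theorem \cite[Theorem 5.3.11]{Gorenstein},
applied to each Sylow subgroup, $N$ has a characteristic subgroup $Q$ of class
at most $2$ on which $P$ acts faithfully. As the action is coprime, $P$ is
also faithful on $Q/\Phi(Q)$. Let $U_1,\dots,U_r$ be the Sylow subgroups of
$Q/\Phi(Q)$, and put $P_0=P$ and $P_i=\bC_{P_{i-1}}(U_i)$. Then $P_r=1$, and
Corollary~\ref{coprime} gives $k(P_{i-1}/P_i)\le|U_i|$. With
Lemma~\ref{classtwo} we obtain
\[k(P)\le|Q:\Phi(Q)|\le|Q:Q'|\le m(Q,V)\le m(H,V).\qedhere\]
\end{proof}

\begin{proposition}\label{twothree}
We have $\kappa(H,V)\le m(H,V)$. If $|V|\le32$, then $\kappa(H,V)\le1$.
\end{proposition}

\begin{proof}
The number $k(H,V)$ counts the $H$-orbits on the pairs $(v,h)$ with
$h\in H_v$. Let $Y$ be a set of representatives of the classes of $p$-elements
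of $H$, and let $K_y$ be a Hall $p'$-subgroup of $\bC_H(y)$ for $y\in Y$.
Every orbit contains a pair $(v,ys)$ with $y\in Y$, $v\in\bC_V(y)$ and
$s\in(K_y)_v$. The argument for \eqref{faithful} shows that $K_y$ is faithful
on $\bC_V(y)$. So the coprime case of Theorem~\ref{kGV} gives
\[k(H,V)\le\sum_{y\in Y}k(K_y,\bC_V(y))\le|Y|\,|V|\le k(P)|V|,\]
where $P$ is a Sylow $p$-subgroup. The first assertion follows from
\eqref{kappa} and Lemma~\ref{sylow}.

Now let $|V|=p^n\le32$. If $n\le2$, then $H_u\cap H_w=1$ for two vectors $u,w$
spanning $V$. One of them has $|H_v|\le|H:H_v|$, and we are done.

If $n\ge3$, then $|\bF^*(H)|$ divides $3^2\cdot5\cdot7\cdot31$ (for $p=2$) or
$2^5\cdot13$ (for $p=3$). By Burnside's normal complement and $p^aq^b$
theorems, $\bF^*(H)$ is solvable, so it equals $F=\bF(H)$. Moreover $F$ is
abelian. For $p=2$ this is clear from its order. For $p=3$ the group
$\bO_2(H)$ fixes one of the $13$ lines of $V$, so it is diagonalizable by
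Clifford's theorem. Lemma~\ref{classtwo} yields $v$ with $F_v=1$. Then
$|H:H_v|\ge|F|$, and it suffices to show that $k(H_v)\le|F|$.

If $F$ is cyclic, then $|H_v|\le|H:F|\le|\Aut(F)|\le|F|$. Otherwise $V$ has
several homogeneous components under $F$, which $H$ permutes transitively.
Since $F$ acts trivially on invariant lines over $\FF_2$, there are either
three lines over $\FF_3$ or two planes over $\FF_2$. In the first case the
diagonal matrices of $H$ lie in $F$, so $H_v$ embeds in $\Sym(3)$ and
$k(H_v)\le3<|F|$. In the second case $H\le\Sym(3)\wr\Sym(2)$ and $|F|=9$, so
$|H_v|\le8$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{final}

Since $\bF(G/\Phi(G))=\bF(G)/\Phi(G)$ and $b(G/\Phi(G))\le b(G)$, we may
assume that $\Phi(G)=1$. The normal $\pi$-subgroup $\bF^*(G)$ is solvable, so
$\bF(G)=\bF^*(G)$ contains its centralizer. By Gasch\"utz's theorems
\cite[III.4.4 and III.4.5]{Huppert}, $\bF(G)$ is abelian and
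$G=\bF(G)\rtimes H$, where $H$ acts completely reducibly on $\bF(G)$. Thus
$V=\Irr(\bF(G))$ is a faithful completely reducible module for the
$\pi$-solvable group $H$.

We claim that $\kappa(H,V)\le m(H,V)$, and that $\kappa(H,V)\le1$ if neither
$64$ nor $81$ divides $|V|$. In the notation of Lemma~\ref{sum}, the group
$\bar H$ acts faithfully and completely reducibly on $U$, and so does $N$ on
$W$, by Clifford's theorem. By that lemma and induction, it is enough to prove
the claim for irreducible modules, say of characteristic $p\in\pi$. For
$p\ge5$ it follows from Theorem~\ref{kGV} and \eqref{kappa}. For $p\le3$ it is
Proposition~\ref{twothree}.

Finally, the description of $\Irr(G)$ in Section~\ref{stabilizers} shows that
$b(G)\ge|H:H_v|\,b(H_v)$ for all $v\in V$. In particular $m(H,V)\le b(G)$.
Since $|H_v|\le k(H_v)b(H_v)^2$, we also have
\[|H|\le|H:H_v|\,k(H_v)\,b(H_v)^2\le\frac{k(H_v)}{|H:H_v|}\,b(G)^2\]
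for all $v$. Hence $|G:\bF(G)|\le\kappa(H,V)\,b(G)^2$, and both assertions
follow from the claim. \qed

\end{document}
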